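\documentclass[11pt]{amsart}
\usepackage{amssymb,latexsym}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\tb}{tb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Minimal genus in 4-manifolds up to a linear error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a converse to the adjunction inequality that holds in every smooth, closed, oriented 4-manifold: each class $A$ is represented by an embedded surface of genus at most $\frac12|A\cdot A|+C\|A\|$. Several classes can be represented at once with the least possible number of intersections. Under bounded geometry the norm can be replaced by area, with a universal constant. This determines the minimal genus up to a linear error for all classes of non-negative square when $b^+=1$ or the manifold is symplectic, and for all classes in surface bundles. When $b^+=1$, the cohomological bound of Dai, Ho and Li is therefore off by at most a linear term. We show that it is off by a linear term on every manifold with $2\tilde\chi+3\sigma<0$.
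\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Throughout, $X$ is a smooth 4-manifold that is closed, connected and oriented, and $\|\cdot\|$ is a norm on $H_2(X;\R)$. Surfaces are smooth and oriented, and they are closed unless a boundary is mentioned.

\begin{definition}
The minimal genus $mg_X(A)$ of $A\in H_2(X;\Z)/{\rm Tor}$ is the least genus of a connected embedded surface in the class $A$.
\end{definition}

Surveys of this function can be found in \cite{La,DL}. Gauge theory bounds it from below by $\frac12A\cdot A$ plus a term of degree one in $A$. This holds when $X$ has a Seiberg--Witten basic class \cite{KM,MST,OS}, and also for every $X$ with $b^+=1$ \cite{S,DHL}.

Matching upper bounds have required special information, such as a symplectic form \cite{LL}, a large diffeomorphism group \cite{W}, or an explicit system of surfaces \cite{SS}. For a general $X$ there are two classical constructions.
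\begin{itemize}
\item Parallel copies of one surface give the right leading term along one ray (see \cite[Proposition 12.1]{S}), but the error depends on the ray.
\item Parallel copies of a basis work for all classes, but give a genus of order $\|A\|^2$. For an indefinite form this can be far larger than $|A\cdot A|$.
\end{itemize}
Our main result says that the algebraic cancellation in $A\cdot A$ can always be realized geometrically at a linear cost.

\begin{theorem}\label{main}
For every $X$ there is a constant $C$ such that
$$mg_X(A)\le \tfrac12|A\cdot A|+C\|A\|\qquad\text{for all }A.$$
More generally, any classes $A_1,\dots,A_r$ are represented by connected embedded surfaces $\Sigma_1,\dots,\Sigma_r$ such that, for $s\ne t$, $\Sigma_s$ meets $\Sigma_t$ transversally in exactly $|A_s\cdot A_t|$ points, and
$$g(\Sigma_s)\le \tfrac12|A_s\cdot A_s|+Cr\sum_{t=1}^r\|A_t\|.$$
\end{theorem}

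There is no hypothesis on the fundamental group or the intersection form. The constant can be read off from a Kirby diagram (Theorem \ref{diagram}), and it is local in the following sense. For a Riemannian metric on $X$, let $\area(A)$ be the infimum of the areas of the Lipschitz integral cycles in the class $A$.

\begin{theorem}\label{area}
There is a universal constant $C$ with the following property. If $X$ has a metric with sectional curvatures in $[-1,1]$ and injectivity radius at least $1$, then
$$mg_X(A)\le \tfrac12|A\cdot A|+C\area(A)\qquad\text{for all }A.$$
\end{theorem}

To state the consequences for $b^+=1$, we recall the bound of Dai, Ho and Li. Let $T$ be the cup product on $H^1(X;\Z)$, let $\tilde b_1$ be its rank, and put $\tilde\chi=2+b_2-2\tilde b_1$. We identify $H_2$ with $H^2$.

\begin{definition}[\cite{DHL}]
Suppose $b^+(X)=1$. A characteristic class $c$ is an adjunction class if $c\cdot c>\sigma$, or if $c\cdot c\ge2\tilde\chi+3\sigma$ and, in case $T\neq0$, $c$ is not orthogonal to the image of $T$. Put $h(0)=0$, and for $A\ne0$ put
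$$h(A)=\max_c\Big(1+\frac{A\cdot A-|c\cdot A|}{2}\Big),$$
where $c$ runs over the adjunction classes.
\end{definition}

They prove that $mg_X(A)\ge h(A)$ when $A\cdot A\ge0$. They also prove that if $2\tilde\chi+3\sigma\ge0$, then some manifold with the cohomology algebra of $X$ attains this bound wherever it is non-negative \cite[Theorems 1.4 and 1.5]{DHL}. We determine the order of the error for an arbitrary $X$.

\begin{theorem}\label{bplus}
Suppose $b^+(X)=1$.
\begin{enumerate}
\item There is a constant $C$ such that $h(A)\le mg_X(A)\le h(A)+C\|A\|$ whenever $A\cdot A\ge0$.
\item If $2\tilde\chi+3\sigma<0$, there is a class $A$ of square zero such that $h(kA)\le1$ and $mg_X(kA)\ge k+1$ for all $k\ge1$.
\end{enumerate}
\end{theorem}

Thus for $b^+=1$ the intersection form determines $mg_X$ on classes of non-negative square up to a linear error. Part (2) shows that the linear terms in Theorems \ref{main} and \ref{bplus} cannot be replaced by sublinear ones. For larger $b^+$ we obtain the following.

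\begin{cor}\label{symplectic}
If $X$ is symplectic, then $mg_X(A)=\frac12A\cdot A+O(\|A\|)$ for $A\cdot A\ge0$. If $X$ is an oriented surface bundle over a surface with fiber genus at least two, then $mg_X(A)=\frac12|A\cdot A|+O(\|A\|)$ for all $A$.
\end{cor}

Gabai \cite{G} proved that the singular and embedded Thurston norms of a 3-manifold agree. Theorem \ref{area} gives a coarse four-dimensional analogue. Let $sg_X(A)$ be the least genus of a connected surface with a continuous map to $X$ representing $A$.

\begin{cor}\label{gabai}
For $\kappa,\iota>0$ there is a constant $C(\kappa,\iota)$ with the following property. If $X$ has sectional curvatures in $[-1,-\kappa^2]$ and injectivity radius at least $\iota$, then
$$sg_X(A)\le mg_X(A)\le\tfrac12|A\cdot A|+C(\kappa,\iota)\,sg_X(A)\qquad\text{for all }A.$$
\end{cor}

We close the introduction with some remarks.

Theorem \ref{main} has no matching lower bound in general, because of Wall's spheres \cite{W}. It does have one for every $X$ if we only allow surfaces that cross the 2-handles of a fixed handle decomposition without cancellation (Theorem \ref{cocore}). It also matches Strle's inequality for configurations of disjoint surfaces (Corollary \ref{strle}).

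The construction is elementary. Its closest predecessor is Baader's theorem \cite[Theorem 2]{B} on the cobordism distance between two torus links. The idea of treating a block of crossings as a rectangle and running the Euclidean algorithm is his, and Lemma \ref{euclid} is his argument. We extend it to arbitrarily many rectangles of both signs, with a constant independent of their number, and to intersections between different surfaces. We then apply it to the crossings of a Kirby diagram.

We do not identify the linear term. We also obtain no new lower bound for $mg_X$ in definite manifolds with $b_2\geq2$, or on negative classes when only one orientation carries an adjunction inequality. In those cases we do not know when the coefficient $\frac12$ is optimal.

\section{Moves on links and rectangles of crossings}

\subsection{Colored links}

Let $Y$ be a closed, connected, oriented 3-manifold. A \emph{colored link} in $Y$ is an oriented link, possibly empty, with each component labelled by one of the colors $1,\dots,r$. We use two kinds of moves.
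\begin{itemize}
\item The \emph{free moves} are isotopies, and births and deaths of circles bounding discs disjoint from the rest of the link.
\item The \emph{paid moves} are oriented band moves between arcs of the same color, and crossing changes between arcs of different colors.
\end{itemize}
Let $d(L,L')$ be the least number of paid moves in a sequence of moves from $L$ to $L'$. It is symmetric and satisfies the triangle inequality. A sequence of moves traces out one embedded surface with boundary of each color in $Y\times[0,1]$. These surfaces meet transversally, with one intersection point for each crossing change.

If $L$ is a link in $S^3$, we write $L_0\sqcup L$ for the result of placing $L$ in a ball disjoint from $L_0\subset Y$. Moves in $S^3$ can be carried out in that ball, so
$$d(L_0\sqcup L,\,L_0\sqcup L')\le d(L,L').$$
Erasing a color from a sequence of moves does not increase the number of paid moves. So a shortest sequence from $L$ to $L'$ needs only the colors that occur in $L$ or $L'$.

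\begin{lemma}\label{split}
Suppose $L$ meets a cylinder $D^2\times[0,1]\subset Y$ in a color-preserving braid $\beta$ with $n$ strands, all oriented upwards. Let $L'$ be obtained by replacing $\beta$ with the trivial braid, and let $\hat\beta\subset S^3$ be the closure of $\beta$. Then $n$ band moves take $L$ to $L'\sqcup\hat\beta$.
\end{lemma}

\begin{proof}
Place $\hat\beta$ so that its $n$ closing arcs run downwards next to the trivial braid in $L'$. Perform $n$ nested band moves between these two antiparallel families. Each strand of $L'$ now makes a detour through $\beta$, and the result is $L$. Reverse these moves.
\end{proof}

\subsection{Rectangle families}

\begin{definition}\label{rect}
A rectangle family is a family of colored links $R(p,q)\subset S^3$, indexed by integers $p\ge0$ and $q\in\Z$, such that
\begin{itemize}
\item[(R1)] $d\big(R(p,q+q'),\,R(p,q)\sqcup R(p,q')\big)\le p+|q'|$,
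\item[(R2)] $d\big(R(p+p',q),\,R(p,q)\sqcup R(p',q)\big)\le p'+|q|$,
\item[(R3)] $d\big(R(p,q),\emptyset\big)\le p|q|$.
\end{itemize}
We call $pq$ the signed area of $R(p,q)$.
\end{definition}

In words, splitting off a rectangle costs at most half its perimeter, and deleting a rectangle costs at most its area. If $R(p,q)$ is a rectangle family, then so is $R(p,-q)$.

We need two examples. Let $\mathcal T(p,q)$ be the torus link obtained by closing the braid $(\sigma_1\cdots\sigma_{p-1})^q$, with all components of one color. Put $\mathcal T(0,q)=\emptyset$.

For two distinct colors $s$ and $t$, let $\mathcal G(p,q)$ consist of the closed trivial $p$-braid of color $s$ and $|q|$ parallel rings of color $t$ around all its strands. Each ring has linking number ${\rm sign}(q)$ with each strand. Thus $\mathcal G(p,q)$ is the $(p,|q|)$-fold parallel of a Hopf link.

\begin{lemma}\label{families}
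Both $\mathcal T$ and $\mathcal G$ are rectangle families.
\end{lemma}

\begin{proof}
For $\mathcal T$, Lemma \ref{split} gives (R1) with $p$ moves. Up to free moves $\mathcal T(p,q)=\mathcal T(|q|,{\rm sign}(q)p)$, so the same lemma gives (R2) with $|q|$ moves. Smoothing all the crossings of the braid leaves an unlink, which gives (R3).

For $\mathcal G$, start from $\mathcal G(p,q)\sqcup\mathcal G(p,q')$. By $p$ band moves, merge the two closed braids into one, which carries all the rings. Two adjacent rings with opposite orientations are removed by one band move and one death. At most $|q'|$ such pairs have to be removed, so (R1) holds. Exchanging the roles of the two components of the Hopf link gives (R2) with $|q|$ moves. Finally, $p|q|$ crossing changes free the rings and leave an unlink.
\end{proof}

\subsection{Cancelling rectangles}

Fix a rectangle family $R$. The first step is Baader's argument \cite{B}.

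\begin{lemma}\label{euclid}
For $a,b,a',b'\ge0$ and $\epsilon=\pm1$,
$$d\big(R(a,\epsilon b),R(a',\epsilon b')\big)\le|ab-a'b'|+2(a+b+a'+b').$$
\end{lemma}

\begin{proof}
We may take $\epsilon=1$, and we use induction on $a+b+a'+b'$. If one of the four numbers is zero, then $ab+a'b'=|ab-a'b'|$ and (R3) applies. Otherwise we may assume $a\ge a'$.

Suppose $b\ge b'$. By (R1) and (R2), at most $(a+b')+(a'+b')$ paid moves take $R(a,b)$ to
$$R(a,b-b')\sqcup R(a-a',b')\sqcup R(a',b').$$
By (R3), the first two links can be deleted with $ab-a'b'$ paid moves.

Suppose $b<b'$. Split off $R(a',b)$ from both $R(a,b)$ and $R(a',b')$, at a total cost of at most $2(a'+b)$. The remaining links are $R(a-a',b)$ and $R(a',b'-b)$. Their areas differ by $ab-a'b'$, and their parameters add up to $a+b'$. By induction their distance is at most $|ab-a'b'|+2(a+b')$.
\end{proof}

Merging many rectangles one at a time would be too expensive, since each step would cost the perimeter of everything merged so far. We work through dyadic widths instead.

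\begin{prop}\label{cancel}
Let $a_i,b_i\ge1$ and $\epsilon_i=\pm1$, for $i$ in a finite set. Put $W=\sum\epsilon_ia_ib_i$ and $P=\sum(a_i+b_i)$. Then
$$d\Big(\bigsqcup_iR(a_i,\epsilon_ib_i),\,\emptyset\Big)\le|W|+20P.$$
\end{prop}

\begin{proof}
We may assume that the index set is not empty. Let $u_i=\min(a_i,b_i)$ and $v_i=\max(a_i,b_i)$, and put $U=\sum u_i$ and $V=\sum v_i$.

{\bf Step 1.} Let $w_i$ be the power of two with $u_i\le w_i<2u_i$, and put $m_i=\lfloor u_iv_i/w_i\rfloor\le v_i$. Then $0\le a_ib_i-w_im_i<2u_i$. By Lemma \ref{euclid}, replacing $R(a_i,\epsilon_ib_i)$ by $R(w_i,\epsilon_im_i)$ costs at most
$$2u_i+2(u_i+v_i+2u_i+v_i)=8u_i+4v_i.$$
This step costs at most $8U+4V$ and changes the total signed area by at most $2U$.

{\bf Step 2.} Let $2^J\le2U$ be the largest $w_i$. Put $c_0=0$ and, for $0\le j\le J$,
$$M_j=c_j+\sum_{w_i=2^j}\epsilon_im_i,$$
where $c_{j+1}$ is $M_j/2$ rounded towards zero. Since $|c_{j+1}|\le|M_j|/2$, we have
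\begin{equation}\label{sumM}
\sum_j|M_j|\le2\sum_im_i\le2V.
\end{equation}

Create $R(1,0)$, which is free by (R3). For $j=0,\dots,J$ in turn, use (R1) to merge each $R(2^j,\epsilon_im_i)$ with $w_i=2^j$ into $R(2^j,c_j)$. This produces $R(2^j,M_j)$. If $j<J$, then replace $R(2^j,M_j)$ by $R(2^{j+1},c_{j+1})$.

All the mergers together cost at most $\sum(w_i+m_i)\le2U+V$. The $j$-th replacement changes the signed area by at most $2^j$. By Lemma \ref{euclid} it costs at most
$$2^j+2\big(2^j+|M_j|+2^{j+1}+\tfrac12|M_j|\big)=7\cdot2^j+3|M_j|.$$
By \eqref{sumM}, the replacements cost at most $14U+6V$ in all. They change the signed area by at most $2U$.

{\bf Step 3.} Only $R(2^J,M_J)$ is left, and its area is at most $|W|+4U$. Delete it by (R3). Since $U\le V$, the total cost is at most
$$|W|+28U+11V\le|W|+20(U+V).\qedhere$$
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{area}}

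\subsection{Diagrams}

Fix a handle decomposition of $X$, with any number of 0-handles. Let $X_k$ be the union of the handles of index at most $k$. Write $X_1=H\times[-1,1]$, where $H$ is a 3-dimensional handlebody with the corresponding 0- and 1-handles. Put $S=\partial H$ and $Y=\partial X_1$. Each 1-handle of $H$ has a meridian circle in $S$.

By general position, the attaching circles $K_k$ of the 2-handles can be placed in $S\times(-1,1)\subset Y$ so that their projection to $S$ is generic with respect to the meridians. After adding kinks, we may assume that their framings are the blackboard framings. We call the result a \emph{diagram} of the handle decomposition.

Let $\ell_k$ be the number of times $K_k$ passes through a crossing plus the number of times it meets a meridian. A self-crossing counts twice. A cellular 2-cycle $z$ has an integer coefficient $z_k$ for each 2-handle, and we put
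$$\ell(z)=\sum_k|z_k|\,\ell_k .$$

\begin{theorem}\label{diagram}
Let $z^1,\dots,z^r$ be cellular 2-cycles, with classes $A_1,\dots,A_r$ in $H_2(X;\Z)$. These classes are represented by connected embedded surfaces $\Sigma_s\subset X_2$ with the following properties.
\begin{enumerate}
\item $\Sigma_s$ meets the cocore of the $k$-th 2-handle in exactly $|z^s_k|$ points, and with intersection number $z^s_k$.
\item For $s\neq t$, $\Sigma_s$ meets $\Sigma_t$ transversally in exactly $|A_s\cdot A_t|$ points.
\item $2g(\Sigma_s)\le|A_s\cdot A_s|+21\,r\sum_t\ell(z^t)$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main} assuming Theorem \ref{diagram}]
The group of cellular 2-cycles surjects onto the free abelian group $H_2(X;\Z)/{\rm Tor}$. Choose a linear section $A\mapsto z(A)$. Then $\ell(z(A))\le C\|A\|$ for some constant $C$, and Theorem \ref{diagram} applies.
\end{proof}

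\subsection{Proof of Theorem \ref{diagram}}

For each $s$ and $k$, take $|z^s_k|$ parallel copies of the core of the $k$-th 2-handle. Orient them by the sign of $z^s_k$ and give them the color $s$. Their boundaries form a colored link $L=L_1\cup\dots\cup L_r$ in $S\times(-1,1)$. Its diagram is obtained by replacing each $K_k$ with $r$ bundles of parallel strands, lying side by side. We will take $L$ to the empty link by a sequence of moves in $Y$.

{\bf Step 1. The bundle crossings.} At a crossing of $K_k$ with $K_l$, each of the bundles along $K_k$ crosses each of the bundles along $K_l$. If both bundles are nonempty, with $a$ and $b$ strands, we call this a \emph{bundle crossing} of size $(a,b)$. It consists of $ab$ crossings of the same sign $\epsilon$.

For $s\le t$, let $\mathcal B_{st}$ be the set of bundle crossings in which a bundle of color $s$ passes over a bundle of color $t$. Put
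$$W_{st}=\sum_{\mathcal B_{st}}\epsilon ab,\qquad P_{st}=\sum_{\mathcal B_{st}}(a+b).$$
Let $n$ be the number of points in which the diagram of $L$ meets the meridians. One crossing of $K_k$ with $K_l$ contributes at most $r\sum_s(|z^s_k|+|z^s_l|)$ to $\sum P_{st}$. Hence
\begin{equation}\label{perimeter}
n+\sum_{s\le t}P_{st}\le r\sum_t\ell(z^t).
\end{equation}

We claim that
\begin{equation}\label{writhe}
|W_{st}|=|A_s\cdot A_t|.
\end{equation}
Since $H_2(X_1)=0$, two disjoint links in $Y$ that are null-homologous in $X_1$ have a linking number, namely the intersection number of chains that they bound in $X_1$. Each $L_s$ is null-homologous in $X_1$ because $z^s$ is a cycle. The parallel cores are disjoint, so $A_s\cdot A_t=\pm\lk(L_s,L_t)$. When $s=t$, the second link here is a copy of $L_s$ pushed slightly upwards.

Now raise $L_t$ vertically until it lies above some level $\tau$, with $L_s$ below that level. The two links then bound disjoint chains in $H\times(\tau,1)$ and $H\times(-1,\tau)$, so their linking number is zero. On the way, $L_t$ passes through $L_s$ once for each crossing counted in $W_{st}$. Each passage changes the linking number according to the sign of the crossing. This proves \eqref{writhe}.

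{\bf Step 2. Splitting off rectangles.} A bundle crossing is a braid on $a+b$ coherently oriented strands.

Suppose first that it lies in $\mathcal B_{ss}$. The closure of this braid lies on a disc with two untwisted bands, one passing once over the other. This is a punctured unknotted torus, and the closure runs $a$ times over one band and $b$ times over the other. So the closure is $\mathcal T(a,\epsilon b)$. By Lemma \ref{split}, $a+b$ band moves split off this torus link and replace the bundle crossing by its oriented smoothing.

Suppose next that it lies in $\mathcal B_{st}$ with $s<t$. The braid is the product of a pure braid, in which the two bundles twist once around each other, and the opposite bundle crossing. The closure of the pure braid is the parallel of a Hopf link, so it is a member of the family $\mathcal G$ with the same size and sign. By Lemma \ref{split}, $a+b$ band moves split it off and leave the bundle of color $t$ passing over the bundle of color $s$.

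Doing this at every bundle crossing in every $\mathcal B_{st}$ takes $\sum P_{st}$ band moves. The result is the split union of these rectangles and a link $L^0=L^0_1\cup\dots\cup L^0_r$. In $L^0$ no color crosses itself, and at each crossing the larger color is on top.

{\bf Step 3. Cancelling the rectangles.} The complement of a link in $Y$ is connected. So the rectangles coming from $\mathcal B_{st}$ can be gathered in one ball, disjoint from everything else. By Proposition \ref{cancel} and \eqref{writhe}, they can be deleted with at most
$$|A_s\cdot A_t|+20P_{st}$$
paid moves, which involve only the colors $s$ and $t$. For $s=t$ these are all band moves. For $s<t$, let $x_{st}$ be the number of crossing changes and $y_{st}$ the number of band moves, so that
\begin{equation}\label{mixed}
x_{st}+y_{st}\le|A_s\cdot A_t|+20P_{st}.
\end{equation}

{\bf Step 4. Deleting $L^0$.} After a vertical isotopy, $L^0_s$ is an embedded multicurve in $S\times\{\tau_s\}$, where $\tau_1<\dots<\tau_r$. It meets the meridians in the same points as $L_s$.

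Since $z^r$ is a cycle, $L^0_r$ has algebraic intersection number zero with each meridian. So if it meets a meridian, it does so in two consecutive points of opposite signs. A band move along the arc between them removes both. We repeat this until the multicurve misses all the meridians. It then bounds disjoint discs in the handlebody
$$S\times[\tau_r,1]\ \cup\ H\times\{1\}\ \subset\ Y.$$
These discs miss the other colors, so deaths remove the multicurve. We then treat $L^0_{r-1},\dots,L^0_1$ in the same way. This step uses $n/2$ band moves.

{\bf Step 5. The surfaces.} Place the trace of all these moves in a collar of $Y$ in $X_1$, and add the parallel cores. We obtain closed embedded surfaces $\Sigma'_s\subset X_2$. The map $H_2(X_2)\to H_2(X_2,X_1)$ is injective and sends $[\Sigma'_s]$ to $z^s$, so $\Sigma'_s$ represents $A_s$.

The surface $\Sigma'_s$ has a handle decomposition with one 1-handle for each band move of color $s$. Hence twice the sum of the genera of its components is at most the number of these moves. Join the components by tubes along arcs that avoid the other surfaces and the cocores. This makes each surface connected without changing its total genus. If $\Sigma'_s$ is empty, replace it by a small unknotted sphere.

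For $s<t$, the surfaces of colors $s$ and $t$ meet in $x_{st}$ points. Write $x_{st}=|A_s\cdot A_t|+2e_{st}$. If $e_{st}>0$, join a positive and a negative intersection point by an arc in the surface of color $t$. Choose the arc to avoid the cocores and all other intersection points. Tubing the surface of color $s$ along this arc removes the two points and raises its genus by one. After $e_{st}$ such operations for each pair, we have surfaces $\Sigma_s$ satisfying (1) and (2).

By \eqref{mixed}, $y_{st}+2e_{st}\le20P_{st}$. Adding the contributions of Steps 2 to 5 gives
$$2g(\Sigma_s)\le|A_s\cdot A_s|+21\sum_{t\le t'}P_{tt'}+\frac n2 .$$
Together with \eqref{perimeter}, this proves (3). \qed

\subsection{Proof of Theorem \ref{area}}

A smooth triangulation of $X$ determines a handle decomposition with one $k$-handle for each $k$-simplex. Its cellular chain complex is the simplicial chain complex. The following lemma is a finiteness argument, and its proof is in the Appendix.

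\begin{lemma}\label{bounded}
For each $D$ there is a number $\lambda(D)$ with the following property. If every vertex of the triangulation lies in at most $D$ simplices, then the associated handle decomposition has a diagram with $\ell_k\le\lambda(D)$ for all $k$.
\end{lemma}

We use two standard facts.
\begin{itemize}
\item A closed Riemannian 4-manifold with sectional curvatures in $[-1,1]$ and injectivity radius at least $1$ has a smooth triangulation that is bilipschitz to the complex made of regular unit simplices. The bilipschitz constant and the number of simplices at a vertex have universal bounds \cite{BDG,Bo}.
\item In a 4-dimensional complex made of regular unit simplices, a Lipschitz integral 2-cycle of area $\alpha$ is homologous to a simplicial cycle $z$ with $\sum|z_k|\le C_0\alpha$, where $C_0$ is universal. This is the Federer--Fleming deformation theorem, which proceeds by radial projections inside individual simplices; see \cite{FF} and \cite[Section 10.3]{E}.
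\end{itemize}
So every Lipschitz cycle of area $\alpha$ in the class $A$ gives a simplicial cycle $z$ in the same class with $\ell(z)\le C_1\alpha$, for a universal $C_1$. Theorem \ref{diagram} with $r=1$ gives $2\,mg_X(A)\le|A\cdot A|+21C_1\alpha$. Now take the infimum over all such cycles. \qed

\section{Applications}

\subsection{Proof of Theorem \ref{bplus}}

Adjunction classes exist, since there are characteristic classes of arbitrarily large square. Fix one such class $c$. For $A\ne0$ with $A\cdot A\geq 0$,
$$h(A)\ge\tfrac12A\cdot A-\tfrac12|c\cdot A|.$$
So Theorem \ref{main} gives the upper bound in (1). The lower bound is \cite[Theorem 1.4]{DHL}.

For (2) we use the following facts from \cite{DHL}. The number $\tilde b_1$ is even, the image of $T$ lies in an isotropic line, and
$$2\tilde\chi+3\sigma=\sigma+8-4\tilde b_1.$$
Fix a forward cone. A spin$^c$ structure whose first Chern class is an adjunction class $c$ has two Seiberg--Witten invariants ${\bf SW}_\pm$, one for each chamber. They have these properties.
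\begin{itemize}
\item ${\bf SW}_+\ne{\bf SW}_-$ \cite[Section 3.1]{DHL}.
\item Let $\Sigma$ be a connected embedded surface of square zero and positive genus whose class lies in the closure of the forward cone. Then
\begin{equation}\label{km}
2g(\Sigma)-2\ge|c\cdot\Sigma|,
\end{equation}
provided that either $c\cdot\Sigma>0$ and ${\bf SW}_+\ne0$, or $c\cdot\Sigma<0$ and ${\bf SW}_-\ne0$ \cite[Lemma 3.6]{DHL}.
\end{itemize}

Choose a primitive class $F$ of square zero. If $T\ne0$, take it on the line containing the image of $T$. If $T=0$, then $\sigma<-8$, so the intersection form is indefinite and such a class exists. Choose $B$ with $B\cdot F=1$.

A characteristic class pairs evenly with $F$. Adding a multiple of $2B$, we find a characteristic class $c$ with $c\cdot F=2$. Adding $2F$ to $c$ raises its square by $8$. Both $c\cdot c$ and $2\tilde\chi+3\sigma$ are congruent to $\sigma$ modulo $8$, so we can arrange that
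$$c\cdot c=2\tilde\chi+3\sigma=-N<0.$$
Then $c$ is an adjunction class. The class $F'=NF+4c$ satisfies
$$F'\cdot F'=0,\qquad F'\cdot F=8,\qquad c\cdot F'=-2N.$$
In particular, we can choose the forward cone so that its closure contains both $F$ and $F'$.

At least one of ${\bf SW}_\pm$ is nonzero. Put $A=F$ if ${\bf SW}_+\ne0$, and $A=F'$ otherwise. By \eqref{km}, every connected embedded surface of positive genus in the class $kA$ has genus at least $k+1$. There is no sphere in this class, since adding a handle to it would give a torus. Finally, $h(kA)\le1$ because $A\cdot A=0$. \qed

\subsection{Larger $b^+$}

\begin{proof}[Proof of Corollary \ref{symplectic}]
The upper bounds are Theorem \ref{main}. Let $X$ be symplectic. If $b^+=1$, the lower bound follows from Theorem \ref{bplus}. If $b^+>1$, the canonical class is a basic class \cite{Ta}. The adjunction inequality \cite{KM,MST} then gives $2g-2\ge A\cdot A$ for connected surfaces with $g\ge1$ and $A\cdot A\ge0$. Hence $mg_X(A)\ge\frac12A\cdot A$.

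An oriented surface bundle with fiber genus at least two is symplectic for both of its orientations \cite{Th}. So the second statement follows from the first.
\end{proof}

Without any assumption on Seiberg--Witten invariants, Theorem \ref{main} is sharp for configurations.

\begin{cor}\label{strle}
Suppose $b_1(X)=0$ and $b^+(X)=r\geq1$. For pairwise orthogonal classes $A_1,\dots,A_r$ of positive square, let
$$e(A_1,\dots,A_r)=\min\ \max_s\big(2g(\Sigma_s)-A_s\cdot A_s\big),$$
where the minimum is over all disjoint, connected, embedded representatives. Then $|e(A_1,\dots,A_r)|\le C\sum\|A_s\|$, with $C$ independent of the classes.
\end{cor}

\begin{proof}
The upper bound is Theorem \ref{main}. For the lower bound, fix a characteristic class $c$ with $c\cdot c>\sigma$. Strle's theorem \cite[Theorems A and B]{S} says that, for any such disjoint surfaces,
$$2g(\Sigma_s)-2\ge A_s\cdot A_s-|c\cdot A_s|$$
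for at least one $s$.
\end{proof}

\subsection{Surfaces and cocores}

Fix a handle decomposition of $X$. Every embedded surface is isotopic to one in the interior of $X_2$ that is transverse to the cocores of the 2-handles. The next inequality comes from the familiar device of making a Kirby diagram Legendrian; compare \cite{AM}.

\begin{theorem}\label{cocore}
There is a constant $C$ with the following properties.
\begin{enumerate}
\item A connected embedded surface $\Sigma\subset X_2$ that meets the cocores transversally in $n$ points satisfies $2g(\Sigma)\ge|\Sigma\cdot\Sigma|-Cn$.
\item For a cellular 2-cycle $z$, let $g(z)$ be the least genus of a connected embedded surface in $X_2$ that meets the $k$-th cocore transversally in exactly $|z_k|$ points, with intersection number $z_k$, for every $k$. Then
$$\big|\,2g(z)-|z\cdot z|\,\big|\le C\sum_k|z_k|.$$
\end{enumerate}
\end{theorem}

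\begin{proof}
Part (2) follows from (1) and Theorem \ref{diagram}, so we prove (1).

Attach cancelling 2-handles to $X_1$, away from the $K_k$, to turn it into $B^4$. The $K_k$ become a link in $S^3$ with integer framings $f_k$. Fix a Legendrian representative of this link, stabilized so that $t_k=f_k-\tb(K_k)\ge0$ for all $k$.

Suppose $\Sigma$ meets the $k$-th cocore in $n_k$ points. After an isotopy, it meets the $k$-th 2-handle in $n_k$ parallel cores. If $n=0$, then $\Sigma\cdot\Sigma=0$ and there is nothing to prove. Otherwise $\Sigma_0=\Sigma\cap X_1$ is a connected surface with boundary in $B^4$, and $-\chi(\Sigma_0)=2g(\Sigma)-2+n$. Its boundary $L$ consists of $n_k$ parallels of each $K_k$ in the framing $f_k$, with some orientations.

To make $L$ Legendrian, take $n_k$ vertical translates of the front of $K_k$, and insert $t_k$ positive full twists along a segment without cusps. Each of these components has Thurston--Bennequin number $f_k-t_k$. The square $\Sigma\cdot\Sigma$ is the sum of all entries of the linking matrix of $L$, with the framings $f_k$ on the diagonal. Therefore
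$$\tb(L)=\Sigma\cdot\Sigma-\sum_kn_kt_k.$$
Rudolph's slice-Bennequin inequality \cite{Ru} states that $\tb(L)\le-\chi(\Sigma_0)$. Thus
$$2g(\Sigma)\ge\Sigma\cdot\Sigma-(1+\max_kt_k)\,n.$$
The same argument for the opposite orientation of $X$ completes the proof.
\end{proof}

\begin{example}
In $2\CP^2\#2\overline{\CP}{}^2$, Wall \cite{W} represents every primitive non-characteristic class by a sphere. Consider the class $(k,k-1,0,0)$. Its intersection numbers with the four standard lines add up to $2k-1$. Apply Theorem \ref{cocore} to the handle decomposition whose cocores are these lines with a disc removed. It shows that any sphere in this class transverse to the lines meets them in at least $\epsilon k^2$ points, for a fixed $\epsilon>0$.
\end{example}

\subsection{Proof of Corollary \ref{gabai}}

Only the upper bound needs proof. Let $g=sg_X(A)$. If $g=0$, then $A=0$, because $X$ is aspherical. Otherwise, divide a singular surface of genus $g$ in the class $A$ into $4g-2$ triangles and straighten them by geodesic coning. When the curvature is at most $-\kappa^2$, a straight triangle has area at most $\pi/\kappa^2$ \cite{IY}. Hence
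$$\area(A)\le4\pi g/\kappa^2.$$
Multiply all lengths by $\max(1,1/\iota)$ and apply Theorem \ref{area}. \qed

\appendix
\section{Proof of Lemma \ref{bounded}}

We work in the piecewise linear category. In dimension four a piecewise linear structure has a unique smoothing, so the resulting diagram also describes the smooth structure.

The handle of a simplex $\Delta$ is the star of its barycenter in the second barycentric subdivision. Let $N(\Delta)$ be the union of the closed stars of the vertices of $\Delta$. It determines the handles of $\Delta$ and of its faces, together with their attaching maps.

Order the vertices of $X$. Regard $N(\Delta)$ as an oriented complex with ordered vertices and a marked simplex. For a given $D$ these objects fall into finitely many isomorphism types, and an isomorphism between two of them is unique. We make each of the following choices once for each type.

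{\bf Vertices.} The boundary of a 0-handle contains disjoint 3-balls, which are the feet of the 1-handles. Their complement contains disjoint arcs of the attaching circles. Identify the 0-handle with $B^3\times[-1,1]$ so that the feet have the form $D^2\times[-1,1]$, for discs $D^2\subset\partial B^3$. In the complement of the feet, $B^3\times\{\pm1\}$ is a regular neighborhood of a graph. By general position we can therefore choose the identification so that the arcs lie in $\partial B^3\times(-1,1)$ and have a generic projection.

{\bf Edges.} Each end of a 1-handle is now identified with $D^2\times[-1,1]$. The manifold $X$ is oriented, and orientation-preserving homeomorphisms of a ball are isotopic. So these identifications extend to an identification of the handle with $(D^2\times[0,1])\times[-1,1]$. The attaching circles cross the handle as a braid in $S^2\times[0,1]$. Keeping its ends fixed, move the braid off the two sets $D^2\times[0,1]\times\{\pm1\}$, and make its projection to $\partial D^2\times[0,1]$ generic.

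{\bf Triangles.} These choices give a projection of each attaching circle. Add small kinks until its blackboard framing is the framing of the 2-handle. The number of kinks depends only on the type of $N(\Delta)$.

Only finitely many choices were made. So there is a bound, depending only on $D$, on the number of crossings and meridian intersections over any one 0- or 1-handle, and on the number of kinks on any one circle. Each attaching circle runs over three 0-handles and three 1-handles. Hence $\ell_k$ is bounded in terms of $D$. \qed

\end{document}
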